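\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{prob}[prop]{Problem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}

\title{A septic surface with 102 nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a surface of degree seven in $\PP^3$, defined over $\QQ$, whose singular locus consists of exactly $102$ nodes. The previous record in characteristic zero was $99$, and Varchenko's upper bound is $104$. Our surface is the discriminant of a quadric surface bundle. The total space carries a second quadric bundle structure, whose discriminant contains a quintic surface, and we locate the hidden nodes of the septic on this quintic.
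\end{abstract}

\maketitle

\section{Introduction}

Let $\mu(d)$ be the largest number of singular points of a complex surface of degree $d$ in $\PP^3$ whose singularities are all nodes, that is, ordinary double points. Cayley's cubic and Kummer's quartic realise $\mu(3)=4$ and $\mu(4)=16$. Togliatti \cite{Tog} found a quintic with $31$ nodes, which is optimal by a theorem of Beauville \cite{Bea}. Barth \cite{Bar} found a sextic with $65$ nodes, which is optimal by a theorem of Jaffe and Ruberman \cite{JR}. We refer to \cite{C+} for a recent account.

The first open case is $d=7$. Varchenko's spectral bound \cite{Var} gives $\mu(7)\le 104$. Chmutov \cite{Chm} constructed a septic with $93$ nodes, and in 2004 Labs \cite{Lab} reached $99$ by a computer search among surfaces with dihedral symmetry. He also found a septic with $100$ nodes in characteristic $5$. To our knowledge, $99\le\mu(7)\le104$ is still the best published estimate.

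\begin{prob}\label{prob}
Can a complex septic surface have more than $99$ nodes? How close can it come to Varchenko's bound?
\end{prob}

We answer the first question and come within two nodes of the bound. In affine coordinates $x,y,z$, set
\begin{align*}
A&=x^2+x-13y+88, & B&=121y^2+1300x-600y-13900,\\
C&=121x^2+7249x+7175y-50336, & D&=25y^2-308x-852y+4124,\\
C_\pm&=C\pm2500z, & D_\pm&=D\pm10yz+z^2.
\end{align*}
Group the six quadrics $A,B,C_\pm,D_\pm$ into three products
\[
K_0=100AB,\qquad K_+=C_+D_+,\qquad K_-=C_-D_-,
\]
and define
\begin{equation}\label{f}
f=K_0^2+K_+^2+K_-^2-2K_0K_+-2K_0K_--2K_+K_-.
\end{equation}

\begin{main}
The polynomial $f$ has degree $7$. The surface $S\subset\PP^3_\CC$ that it defines has exactly $102$ singular points, and all of them are nodes. In particular,
\[
102\le\mu(7)\le104.
\]
\end{main}

\begin{corollary}\label{cor}
For every $0\le\delta\le102$ there is a complex septic surface with exactly $\delta$ nodes and no other singularities. The surface $S$ moves in a family of $102$-nodal septics with two moduli.
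\end{corollary}

We do not decide here whether $103$ or $104$ nodes can occur.

Two classical ideas underlie the construction. First, \eqref{f} is the rationalised form of $\sqrt{K_0}+\sqrt{K_+}+\sqrt{K_-}=0$. With six linear forms in place of our six quadrics, this is the irrational equation of the Kummer quartic \cite{Hud}. With quadrics one expects an octic, but the quartic parts of $K_0,K_+,K_-$ are the squares of
\[
-110xy,\qquad 11x(5y+z),\qquad 11x(5y-z).
\]
These three forms add up to zero, so the degree drops.

Second, nodes on the total space of a quadric bundle produce nodes on its discriminant. This is how Togliatti's quintic arises from a nodal cubic fourfold, see \cite{Bea,Cat,C+}. In our case the total space is a quadric bundle in two ways. The second discriminant contains a quintic surface, whose singularities can be read off from a reducible plane sextic. The resulting count is given in Table~\ref{summary}.

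\begin{table}[ht]
\caption{The $102$ nodes of $S$.}\label{summary}
\begin{tabular}{lcl}\toprule
origin & number & reference\\ \midrule
intersections of the six quadrics & $78$ & Proposition~\ref{78}\\
the plane at infinity & $6$ & Proposition~\ref{6}\\
a line and a conic in the plane $z=0$ & $2$ & Proposition~\ref{2}\\
the quintic surface & $16$ & Proposition~\ref{16}\\ \bottomrule
\end{tabular}
\end{table}

The coefficients were found by requiring the surface to be invariant under $z\mapsto-z$ and tangent along curves to further quadric cones. The proof does not depend on this. It uses a few polynomial identities over $\QQ$ and some evaluations modulo $103$, for which all the data are given below.

In Section~\ref{gen} we set up the two quadric bundles. Sections~\ref{std}, \ref{planes} and~\ref{quintic} treat the rows of Table~\ref{summary}, and the last of them concludes the proof. Section~\ref{open} lists some questions.

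\section{Generalities on the two quadric bundles}\label{gen}

\subsection{Standard points}
Equation \eqref{f} can be rewritten as
\begin{equation}\label{f2}
f=(K_+-K_-)^2+K_0(K_0-2K_+-2K_-),
\end{equation}
and likewise after any permutation of the three products. The reflection $\iota\colon z\mapsto-z$ exchanges $K_+$ and $K_-$, so it preserves $f$.

\begin{definition}
A point of $\CC^3$ is \emph{standard} if it solves one of the following eleven systems.
\begin{itemize}
\item The eight systems \emph{of the first kind}: one quadric from each of the pairs $\{A,B\}$, $\{C_+,D_+\}$, $\{C_-,D_-\}$ vanishes.
\item The three systems \emph{of the second kind}: both quadrics of one pair vanish, and the two other products are equal.
\end{itemize}
A solution of a system is \emph{simple} if the Jacobian determinant does not vanish there.
\end{definition}

\begin{lemma}\label{standard}
\begin{enumerate}
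\item A simple solution of one of the eleven systems, which solves none of the other ten, is a node of $S$.
\item At a singular point of $S\cap\CC^3$ which is not standard, none of the six quadrics vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a system of the first kind, the three remaining quadrics are nonzero at the point. Hence $K_0,K_+,K_-$ are local coordinates, and $f$ is a nondegenerate quadratic form in them. For a system of the second kind, say $A=B=K_+-K_-=0$, we have $K_+=K_-\ne0$ at the point. Then \eqref{f2} reads $f=(K_+-K_-)^2+uAB$ with $u$ a unit, and $A$, $B$, $K_+-K_-$ are local coordinates.

(2) Each of the six quadrics has a partial derivative which is a nonzero constant. Suppose that one of them, say $A$, vanishes at a non-standard point of $S$. By \eqref{f2} we have $K_+=K_-$ there. Since the point is not standard, $K_+\neq0$ and $B\ne0$. Thus $df=-400K_+B\,dA\ne0$. The other five cases are identical.
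\end{proof}

\subsection{The total space}
Consider the quadratic form in $\kappa,\lambda,\mu,\nu$
\begin{equation}\label{Phi}
\Phi=2500\mu\nu A+\kappa\lambda B+\kappa\mu C_++25\lambda\nu D_++\kappa\nu C_-+25\lambda\mu D_-.
\end{equation}
Its Hessian matrix $M$ has zero diagonal. The products of opposite entries of $M$ are $25K_0$, $25K_+$ and $25K_-$, so $\det M=625f$. Thus $S\cap\CC^3$ is the discriminant of the quadric surface bundle $\Phi=0$.

From now on we put $\kappa=1$ and write $p=(x,y,z)$, $\xi=(\lambda,\mu,\nu)$. Let $Y\subset\CC^3\times\CC^3$ be the hypersurface $\Phi(p,\xi)=0$. Since $\Phi$ has degree two in $p$ as well as in $\xi$, both projections of $Y$ are fibrations in affine quadrics.

\begin{lemma}\label{transfer}
Let $p\in\CC^3$ be a point where none of the six quadrics vanishes. Then $S$ is singular at $p$ if and only if $Y$ has a singular point $(p,\xi)$. In that case $\xi$ is unique, $\lambda\mu\nu\ne0$, and $p$ is a node of $S$ if and only if $(p,\xi)$ is a node of $Y$.
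\end{lemma}

\begin{proof}
Each principal $3\times3$ minor of $M$ is a nonzero multiple of a product of three of the quadrics, so it is nonzero at $p$. In particular we can complete the square in $\xi$ near $p$:
\[
\Phi=\frac{f}{10^4AD_+D_-}+Q_p\bigl(\xi-\xi(p)\bigr),
\]
where $Q_p$ is a nondegenerate quadratic form and $\xi(p)$ is regular. This proves everything except $\lambda\mu\nu\ne0$. For that, note that $M$ has rank $3$ and $(1,\lambda,\mu,\nu)$ spans its kernel. The squares of the coordinates of this vector are proportional to the principal $3\times3$ minors.
\end{proof}

\subsection{Reduction modulo $103$}
We fix an embedding $\QQ_{103}\subset\CC$ and let $\sqrt{-39}\in\ZZ_{103}$ be the square root congruent to $8$. We use Hensel's lemma in the following form. A simple solution over $\FF_{103}$ of $n$ polynomial equations in $n$ unknowns lifts to a simple solution over $\ZZ_{103}$. Distinct solutions have distinct lifts, and a polynomial which is nonzero at a solution is nonzero at its lift. Only square systems will be lifted in this way.

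\section{78 standard nodes}\label{std}

\begin{prop}\label{78}
There are exactly $78$ standard points, and they are nodes of $S$.
\end{prop}

\begin{proof}
Table~\ref{points} lists eight of the eleven systems. The other three are the images under $\iota$ of those marked with a star.

\begin{table}[ht]
\caption{The standard points modulo $103$.}\label{points}
\small
\begin{tabular}{lcl}\toprule
equations & $n$ & solutions $(x,y,z)$\\ \midrule
$A,\ C_+,\ C_-$ & $2$ & $(46,-25,0)$, $(-8,19,0)$\\ \midrule
$A,\ D_+,\ D_-$ & $8$ & $(19,36,0)$, $(-43,11,0)$, $(49,13,0)$, $(-27,37,0)$,\\
 & & $(-40,0,\pm6)$, $(39,0,\pm36)$\\ \midrule
$A,\ D_+,\ C_-$ \ $(*)$ & $4$ & $(15,49,-16)$, $(47,6,-7)$, $(28,-10,-43)$, $(34,27,-22)$\\ \midrule
$B,\ C_+,\ C_-$ & $4$ & $(38,6,0)$, $(-11,-8,0)$, $(37,34,0)$, $(-34,-34,0)$\\ \midrule
$B,\ D_+,\ D_-$ & $4$ & $(18,-19,0)$, $(-13,-49,0)$, $(-21,0,\pm29)$\\ \midrule
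$B,\ D_+,\ C_-$ \ $(*)$ & $8$ & $(15,-51,6)$, $(-40,-14,24)$, $(-12,-20,10)$,\\
 & & $(-48,-37,27)$, $(-33,51,36)$, $(24,29,-14)$,\\
 & & $(10,21,31)$, $(41,17,3)$\\ \midrule
$A,\ B,\ K_+-K_-$ & $12$ & $(6,10,0)$, $(12,-5,0)$, $(21,-29,0)$, $(-41,22,0)$,\\
 & & $(6,10,\pm10)$, $(12,-5,\pm28)$,\\
 & & $(21,-29,\pm50)$, $(-41,22,\pm31)$\\ \midrule
$C_-,\ D_-,\ K_0-K_+$ \ $(*)$ & $12$ & $(34,50,-25)$, $(-7,-12,-21)$, $(-18,39,-41)$,\\
 & & $(1,17,15)$, $(-4,8,51)$, $(-31,-10,7)$,\\
 & & $(-30,49,-31)$, $(-26,-6,6)$, $(30,-39,-14)$,\\
 & & $(17,11,46)$, $(50,-46,-34)$, $(-14,-20,48)$\\ \bottomrule
\end{tabular}
\end{table}

We first check that in each row, $n$ is a B\'ezout bound for the number of irreducible components of the complex solution set.
\begin{itemize}
\item The systems $(A,D_+,D_-)$ and $(B,D_+,C_-)$ consist of three quadrics.
\item For $(A,C_+,C_-)$, $(A,D_+,C_-)$ and $(B,C_+,C_-)$, note that $C_+-C_-$ and $C_--121A$ have degree one.
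\item For $(B,D_+,D_-)$ we have $D_+-D_-=20yz$. On $y=0$ the polynomial $B$ has degree one, and on $z=0$ so does $121D_+-25B$. Each plane contributes at most $2$.
\item For $(A,B,K_+-K_-)$, the equations $A=B=0$ define at most four lines parallel to the $z$-axis. On each of them
\[
K_+-K_-=20z\,(yC+250D+250z^2)
\]
is a cubic polynomial in $z$.
\item For $(C_-,D_-,K_0-K_+)$, put $m=5y-z$. The equation $D_-=0$ expresses $y$, hence $z$, as a quadratic polynomial in $x,m$. Then $C_-=0$ is a conic in the $(x,m)$-plane. On this conic $C_+=5000z$ and $D_+=20yz$, so $K_0-K_+=100(AB-1000yz^2)$, which has degree at most $6$ in $x,m$.
\end{itemize}

Substitution shows that the $n$ points in each row are simple solutions modulo $103$. They lift to $n$ simple complex solutions, so there are no others. The listed points, together with the images under $\iota$ of the starred rows, are pairwise distinct. Hence no point solves two systems, and Lemma~\ref{standard}(1) applies. The total is
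\[
2+8+2\cdot4+4+4+2\cdot8+12+2\cdot12=78.\qedhere
\]
\end{proof}

\section{8 nodes in two planes}\label{planes}

\subsection{The plane at infinity}
Let $f_i$ be the homogeneous part of $f$ of degree $i$. We saw in the introduction that $f_8=0$. Put $T=25y^2-z^2$. Expanding \eqref{f} gives $f_7=193600\,x^2q$, where
\[
q=125yT^2+(325x^3-150x^2y-1782xy^2-5312y^3)\,T+121x^2y^2(77x+213y).
\]
In particular $f$ has degree $7$. The expansion also gives
\begin{equation}\label{f6}
f_6(0,y,z)=40000\,(25z^2+39y^2)(25z^4+2646y^2z^2+88209y^4).
\end{equation}
On the plane $z=0$ we have $f=400AB(25AB-CD)$, and the last factor splits:
\begin{equation}\label{mirror}
f(x,y,0)=14400\,ABLN,
\end{equation}
where
\[
L=17x-27y+649,\qquad N=114x^2+325xy+225y^2-2034x-2650y+7576.
\]

\begin{prop}\label{6}
The surface $S$ has exactly six singular points at infinity, and they are nodes.
\end{prop}

\begin{proof}
The homogeneous equation of $S$ is $f_7+wf_6+w^2f_5+\dots=0$. A point with $w=0$ is singular if and only if $df_7=0$ and $f_6=0$ there.

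On the line $x=0$ we have $df_7=0$, so the singular points are the zeros of \eqref{f6}. There are six of them, all simple and with $y\neq0$. At each of them
\[
q(0,1,z)=(z^2-25)(125z^2+2187)
\]
is nonzero. In the chart $y=1$ we may take $x$, $w$ and $\tau=f_6(0,1,z)$ as local coordinates. The quadratic part of the equation is then $cx^2+w(\tau+ax+bw)$ with $c\ne0$, which is nondegenerate.

We now exclude singular points with $x\ne0$. Such a point would be singular on the curve $q=0$.
\begin{itemize}
\item If $y=0$, then $q=-325x^3z^2$, so the point is $(1:0:0)$. But $f_6(1,0,0)\ne0$ by \eqref{mirror}.
\item If $y=1$ and $z=0$, then $q=9(17x-27)(3x+5)(38x+45)$, which has only simple roots.
\item If $y=1$ and $z\ne0$, then $x,T$ are local coordinates and $q$ is quadratic in $T$. A singular point would give a multiple root of the discriminant
\[
(325x^3-150x^2-1782x-5312)^2-60500x^2(77x+213).
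\]
Modulo $7$ this sextic is $2x^6+3x^5+6x^4+2x^3+6x^2+6x+1$, which is prime to its derivative.\qedhere
\end{itemize}
\end{proof}

\subsection{The plane of symmetry}

\begin{prop}\label{2}
The surface $S\cap\CC^3$ has exactly two non-standard singular points with $z=0$, and they are nodes.
\end{prop}

\begin{proof}
Such a point is singular on the plane curve \eqref{mirror}, and $AB\ne0$ there by Lemma~\ref{standard}(2). The conic $N=0$ is smooth, so the point satisfies $L=N=0$. Modulo $103$ this system has the two simple solutions $(8,10)$ and $(-45,-31)$. Their lifts are all of its complex solutions. They are not standard, since their reductions do not occur in Table~\ref{points}.

By \eqref{f2} we have
\[
f=14400\,ABLN+400\,Pz^2+O(z^4),\qquad P=(yC+250D)^2-AB(C+25000y).
\]
At the two points, $(AB,P)$ reduces to $(29,58)$ and $(40,27)$ respectively. So $AB$ and $P$ are units, and $L,N,z$ are local coordinates. Both points are nodes.
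\end{proof}

\section{16 nodes and a quintic surface}\label{quintic}

\subsection{The second discriminant}
We now project $Y$ to the space of $\xi=(\lambda,\mu,\nu)$. Put
\[
s=\mu+\nu,\qquad t=\mu-\nu,\qquad e=2500\mu\nu+121s.
\]
The map $(\lambda,\mu,\nu)\mapsto(\lambda,s,e)$ is a double cover, \'etale where $t\ne0$. Define the following polynomials in $\lambda,s$:
\begin{align*}
U&=5312s-5325\lambda s-150\lambda+605, &F&=27\lambda-13s-40,\\
V&=1782s-1925\lambda s+325\lambda, &H&=\lambda V^2+sU^2,
\end{align*}
\[
G=13(5312-5325\lambda)s^2+(53475\lambda^2-140724\lambda+82855)s-25(291\lambda^2+120\lambda-242).
\]
Finally, let
\[
\Sigma=13Fe^2+8Ge-16H.
\]
As a polynomial in $\xi$, it has degree five.

\begin{lemma}\label{second}
If $(p,\xi)$ is a singular point of $Y$, then $\xi$ is a singular point of the quintic $\Sigma=0$. Conversely, let $\xi$ be a node of the quintic with $\lambda se\ne0$. Then $Y$ has exactly one singular point $(p,\xi)$. It is a node, and $p$ is given by
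\begin{equation}\label{p}
x=-\frac12-\frac{2V}{e},\qquad \lambda y=10+\frac{13s}{2}-\frac{2sU}{e},\qquad z=\frac{5t(\lambda y-10)}{\lambda s}.
\end{equation}
\end{lemma}

\begin{proof}
Completing the square in \eqref{Phi}, first in $z$ and then in $x$ and $y$, we obtain
\begin{multline*}
\Phi=\frac{\Sigma}{4\lambda e}+e\Bigl(x+\frac12+\frac{2V}{e}\Bigr)^2
+\frac{e}{\lambda s}\Bigl(\lambda y-10-\frac{13s}{2}+\frac{2sU}{e}\Bigr)^2\\
+25\lambda s\Bigl(z-\frac{5t(\lambda y-10)}{\lambda s}\Bigr)^2.
\end{multline*}
This proves the second assertion. Now express the three squares through the partial derivatives of $\Phi$, and use $625t^2+e=s(625s+121)$. We get the polynomial identity
\[
\Sigma=4\lambda e\,\Phi-\lambda\Phi_x^2-s\Phi_y^2-10t\,\Phi_y\Phi_z-\Bigl(25s+\frac{121}{25}\Bigr)\Phi_z^2 .
\]
Its right-hand side vanishes to order at least two at every singular point of $Y$. This proves the first assertion.
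\end{proof}

\subsection{A reducible branch curve}
In the coordinates $\lambda,s,e$, the surface $\Sigma=0$ is birationally a double plane, because
\begin{equation}\label{double}
13F\,\Sigma=(13Fe+4G)^2-16\Delta,\qquad \Delta=G^2+13FH.
\end{equation}
The essential property of our coefficients is that the sextic $\Delta$ has four components. Indeed, expanding both sides shows that
\begin{equation}\label{split}
\Delta=\Bigl(\frac{25}{44}\Bigr)^2(\lambda-1)(225\lambda+104s-121)(R^2+39I^2),
\end{equation}
where
\[
R=968+904\lambda+11156s-5657\lambda s,\qquad I=104\lambda+324s-805\lambda s.
\]
Let $L_1$ be the line $\lambda=1$, let $L_2$ be the line $225\lambda+104s=121$, and let $\Gamma_\pm$ be the smooth conics $R\pm\sqrt{-39}\,I=0$.

\begin{table}[ht]
\caption{Eight nodes of $\Delta$ and the points above them, modulo $103$.}\label{extra}
\footnotesize
\setlength{\tabcolsep}{4pt}
\begin{tabular}{lcccc}\toprule
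 & $(\lambda,s,e)$ & $(\mu,\nu)$ & $(x,y,z)$ & $(A,B,C_+,C_-,D_+,D_-)$\\ \midrule
$\Gamma_+\cap\Gamma_-$ & $(-12,13,-44)$ & $(48,-35)$ & $(35,37,-19)$ & $(43,-51,-11,23,-15,37)$\\
 & $(-32,26,-33)$ & $(-10,36)$ & $(-6,-33,48)$ & $(32,-14,-43,50,-15,44)$\\
$L_2\cap\Gamma_+$ & $(22,12,45)$ & $(3,9)$ & $(5,-27,-25)$ & $(-46,-17,-6,-48,-3,-10)$\\
 & $(-3,-28,14)$ & $(20,-48)$ & $(48,25,14)$ & $(-48,48,44,-19,30,34)$\\
$L_2\cap\Gamma_-$ & $(-38,19,50)$ & $(-10,29)$ & $(-17,1,13)$ & $(38,-17,-45,51,-26,23)$\\
 & $(10,34,48)$ & $(50,-16)$ & $(2,42,-8)$ & $(-40,-10,32,-35,-21,4)$\\
$L_1\cap\Gamma_+$ & $(1,-43,-31)$ & $(27,33)$ & $(-43,49,32)$ & $(21,50,20,-21,25,-23)$\\
$L_1\cap\Gamma_-$ & $(1,40,49)$ & $(-49,-14)$ & $(-42,44,-20)$ & $(2,-3,29,16,2,-11)$\\ \bottomrule
\end{tabular}
\end{table}

\begin{lemma}\label{sigma}
The affine quintic $\Sigma=0$ has exactly $16$ singular points with $\mu\ne\nu$. They are nodes, and $\lambda se\ne0$ at each of them.
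\end{lemma}

\begin{proof}
In $\PP^1\times\PP^1$, the curve $L_1$ has bidegree $(1,0)$, and $L_2,\Gamma_+,\Gamma_-$ have bidegree $(1,1)$. Their pairwise intersection numbers add up to $9$. The two lines meet transversally at $(\lambda,s)=(1,-1)$. Table~\ref{extra} gives eight further transversal intersection points $(\lambda,s)$ modulo $103$, and these lift to $\ZZ_{103}$. The nine points are distinct. By \eqref{split}, they are all the singular points of the affine curve $\Delta=0$, and they are ordinary nodes.

Consider $\Sigma$ as a function of $\lambda,s,e$. At a singular point of $\Sigma=0$ we have $\partial\Sigma/\partial e=2(13Fe+4G)=0$. By \eqref{double}, the point therefore lies above a node of $\Delta$.

It cannot lie above $(1,-1)$. Indeed $F(1,-1)=0$, so $F\Sigma$ would vanish to order at least three. By \eqref{double} the quadratic part of $\Delta$ would then be a square, which is impossible at a node.

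At the other eight nodes $F$ is nonzero, since it is nonzero modulo $103$. By \eqref{double} there is exactly one singular point above each of them, given by $e=-4G/(13F)$, and it is a node. Table~\ref{extra} records $e$ and the two roots $\mu,\nu$ of $X^2-sX+(e-121s)/2500$. In every row $\lambda se\ne0$ and $\mu\ne\nu$. Hence each of these eight nodes has two preimages under the double cover, and both are nodes.
\end{proof}

\subsection{Comparing the two discriminants}

\begin{prop}\label{16}
The surface $S\cap\CC^3$ has exactly $16$ non-standard singular points with $z\ne0$, and they are nodes.
\end{prop}

\begin{proof}
By Lemmas~\ref{second} and~\ref{sigma}, the $16$ nodes $\xi$ of the quintic give $16$ nodes $(p,\xi)$ of $Y$. Table~\ref{extra} shows the reductions of eight of the points $p$, computed from \eqref{p}, together with the values of the six quadrics. The other eight come from exchanging $\mu$ and $\nu$, which replaces $p$ by $\iota(p)$.

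These $16$ points $p$ are distinct and have $z\ne0$. None of the six quadrics vanishes at any of them. So they are not standard, and they are nodes of $S$ by Lemma~\ref{transfer}.

Conversely, let $p$ be a non-standard singular point with $z\ne0$. By Lemmas~\ref{standard}(2) and~\ref{transfer}, there is a singular point $(p,\xi)$ of $Y$ with $\lambda\mu\nu\ne0$. It satisfies
\[
0=\Phi_z=50\lambda sz-250t(\lambda y-10).
\]
If $\mu=\nu$, this reads $100\lambda\mu z=0$, which is impossible. So $\mu\ne\nu$. By Lemma~\ref{second}, $\xi$ is one of the points of Lemma~\ref{sigma}, and $p$ is the corresponding point \eqref{p}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We saw in Section~\ref{planes} that $f$ has degree $7$. A singular point of $S$ is either at infinity, or standard, or non-standard with $z=0$, or non-standard with $z\ne0$. These cases are mutually exclusive. By Propositions~\ref{6}, \ref{78}, \ref{2} and~\ref{16}, there are
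\[
6+78+2+16=102
\]
singular points, and all are nodes. The inequality $\mu(7)\le104$ is Varchenko's \cite{Var}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For a nodal surface of degree $d\le7$ in $\PP^3$, the space of equisingular deformations is smooth of the expected dimension \cite[Theorem 1.1]{Klo}. Equivalently, the nodes impose independent conditions on forms of degree $d$.

The map from a neighbourhood of $[S]$ in the space $\PP^{119}$ of septics to the product $\CC^{102}$ of the versal deformations of the nodes is therefore a submersion. So we can keep any $\delta$ nodes and smooth the others. For $\delta=102$ we get a smooth family of dimension $17$. A nodal septic is of general type, so its stabiliser in $\mathrm{PGL}_4$ is finite. This leaves $17-15=2$ moduli.
\end{proof}

\section{Open problems}\label{open}

We obtained the two moduli of $S$ by deformation theory, without equations.

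\begin{prob}
Parametrise the family of $102$-nodal septics through $S$. Is the variety of all $102$-nodal septics irreducible?
\end{prob}

All the nodes of Labs's septic are real. This is not the case for $S$, since \eqref{f6} has no real zero.

\begin{prob}
Is there a real septic with $102$ real nodes?
\end{prob}

\begin{thebibliography}{Chm}

\bibitem[Bar]{Bar} W.~Barth, \emph{Two projective surfaces with many nodes, admitting the symmetries of the icosahedron}, J. Algebraic Geom. \textbf{5} (1996), 173--186.

\bibitem[Bea]{Bea} A.~Beauville, \emph{Sur le nombre maximum de points doubles d'une surface dans $\PP^3$ $(\mu(5)=31)$}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980, 207--215.

\bibitem[Cat]{Cat} F.~Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}, Invent. Math. \textbf{63} (1981), 433--465.

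\bibitem[C+]{C+} F.~Catanese et al., \emph{Varieties of nodal surfaces, coding theory and discriminants of cubic hypersurfaces}, arXiv:2206.05492.

\bibitem[Chm]{Chm} S.~V.~Chmutov, \emph{Examples of projective surfaces with many singularities}, J. Algebraic Geom. \textbf{1} (1992), 191--196.

\bibitem[Hud]{Hud} R.~W.~H.~T.~Hudson, \emph{Kummer's quartic surface}, Cambridge University Press, 1905.

\bibitem[JR]{JR} D.~B.~Jaffe and D.~Ruberman, \emph{A sextic surface cannot have $66$ nodes}, J. Algebraic Geom. \textbf{6} (1997), 151--168.

\bibitem[Klo]{Klo} R.~Kloosterman, \emph{Nodal surfaces with obstructed deformations}, arXiv:1612.06726.

\bibitem[Lab]{Lab} O.~Labs, \emph{A septic with $99$ real nodes}, Rend. Sem. Mat. Univ. Padova \textbf{116} (2006), 299--313; arXiv:math/0409348.

\bibitem[Tog]{Tog} E.~G.~Togliatti, \emph{Una notevole superficie di $5^\circ$ ordine con soli punti doppi isolati}, Vierteljschr. Naturforsch. Ges. Z\"urich \textbf{85} (1940), 127--132.

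\bibitem[Var]{Var} A.~N.~Varchenko, \emph{On the semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Soviet Math. Dokl. \textbf{27} (1983), 735--739.

\end{thebibliography}

\end{document}
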